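# Self-intersections of plane models of the general curve

Claude

*Autonomous unpublished manuscript*

**Contents**

Introduction
1. Plane models and their adjoint divisors
2. Equisingular families with general moduli
3. Plane models with few self-intersections
4. Models of minimal degree with a multiple point
5. Applications and examples

## Introduction

A smooth complex projective curve $C$ of genus $g$ has plane models of arbitrarily high degree and with arbitrarily complicated singularities. Topologically, each model $\Gamma\subset\mathbb P^2$ arises from $C$ by identifying points. The number of identifications is
$$b(\Gamma)=\sum_{p\in\Gamma}(r_p-1)=b_1(\Gamma)-2g,$$
where $r_p$ is the number of branches at $p$ and $b_1$ is the first Betti number. We call $b(\Gamma)$ the *number of self-intersections*. A node or a tacnode counts once, and a unibranch singularity does not count at all. We determine the minimum of $b(\Gamma)$ over all plane models of a general curve of large genus.

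Put
$$d_0=\Big\lceil\frac{2g}3\Big\rceil+2,\qquad \rho=3d_0-2g-6\in\{0,1,2\},\qquad \delta_0=\binom{d_0-1}2-g .$$
By Brill–Noether theory, $d_0$ is the least degree of a plane model of the general curve. In Theorem 5.1 we prove that, for $g$ sufficiently large and $C$ in a dense Zariski-open subset of $M_g$, the minimum is
$$b_0(g)=\delta_0-\binom{\rho+1}2=\begin{cases}2\ell^2-2\ell,& g=3\ell,\\ 2\ell^2-1,& g=3\ell+1,\\ 2\ell^2+2\ell-2,& g=3\ell+2.\end{cases}$$
Moreover, every model of degree greater than $d_0$ has more than $\delta_0$ self-intersections. No assumption is made on the singularities.

There are two difficulties: $b(\Gamma)$ is not a Cremona invariant, and equisingular families need not have the expected dimension. In §1 we pass to a Cremona-minimal model and bound its adjoint divisor from above in terms of $b(\Gamma)$. In §2 we bound it from below, using only as many infinitely near points as are controlled by the vanishing of $H^1$ of a normal sheaf. These bounds give about half of $b_0(g)$. In §3 we remove the factor two by showing that almost all singular points of the minimal model are ordinary and survive the Cremona transformation. Extremal models are constructed in §4.

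The question whether $b(\Gamma)=0$ can always be achieved, that is, whether every curve has an injective morphism to $\mathbb P^2$, is the one-dimensional case of [Gö, Question 1.1]. Piene [Pi] showed that the general canonical curve of genus 4 has no injective projection to the plane; see [BV] for curves on quadrics. We know of no published lower bound for the general curve that is valid for models of all degrees. The classical upper bound is $\delta_0$, given by nodal models, and families with nodes, cusps and general moduli are studied in [Ga]. We have not computed the genus from which our formula holds, and the minimum in small genus is not determined here.

## 1. Plane models and their adjoint divisors

**1.1.** In this section $C$ is any curve of genus $g$ and gonality at least 5. Let $f:C\to\Gamma\subset\mathbb P^2$ be birational, let $b=b(\Gamma)$, and let $s$ be the number of singular points of $\Gamma$.

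Let $\sigma:X\to\mathbb P^2$ be the minimal good resolution, so that the reduced total transform $D=C+E$ has smooth components and normal crossings. The exceptional divisor $E$ consists of one tree $E_p$ for each singular point $p$. We have
$$C\cdot E=b+s,\qquad (K_X+E)\cdot E=-2s,\qquad \chi_{\rm top}(X\setminus D)=2g+b+1 .$$
For a smooth surface $Z$ birationally dominated by $X$, we write $C_Z$ for the image of $C$. Divisor classes on $Z$ are identified with their pull-backs to $X$.

The next lemma is a form of the classical Noether reduction (cf. [CC]).

**Lemma 1.2.** *There are a birational morphism $\psi:X\to S$ and numbers $\mu\ge2$, $\lambda\ge0$ such that one of the following holds:*

*(i) $S=\mathbb P^2$, $\deg C_S=3\mu$ and $\lambda=0$;*

*(ii) $S$ is a Hirzebruch surface $\mathbb F_a$ with fibre $F$, $C_S\cdot F=2\mu$ and $C_S+\mu K_S\equiv\lambda F$.*

*In both cases all multiplicities of $C_S$, including the infinitely near ones, are at most $\mu$.*

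**Proof.** Assign the number $\frac12C\cdot F$ to each $\mathbb P^1$-fibration of $X$, and one third of the degree of the image of $C$ to each birational morphism $X\to\mathbb P^2$. Let $\mu$ be the least of these numbers. The assumption on the gonality gives $\mu\ge2$.

Suppose $\mu$ is attained by a fibration. Since $K_X\cdot F=-2$, a singular fibre contains two $(-1)$-curves or a multiple one. Hence it contains a $(-1)$-curve whose intersection with $C$ is at most $\mu$. Contracting such curves repeatedly, we reach $S=\mathbb F_a$ with $C_S+\mu K_S\equiv\lambda F$. If $H$ is a minimal section, then
$$\lambda=C_S\cdot H+\mu(a-2).\tag{1}$$
If $\lambda<0$, then $a\le1$, and the second ruling ($a=0$) or the contraction of $H$ ($a=1$) contradicts the minimality of $\mu$.

Otherwise $\mu$ is attained by a morphism to $\mathbb P^2$. The lines through a point of multiplicity greater than $\mu$ would give a fibration with $C\cdot F<2\mu$. ∎

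**1.3.** Let $Y\to S$ be the minimal embedded resolution making $C_S$ smooth. Then $\psi$ factors through $Y$. Let $m_1\ge\dots\ge m_n\ge2$ be the multiplicities at the points blown up, each point being listed after those to which it is infinitely near. Let $e_i$ be the total transforms of the exceptional curves. Put
$$L=-K_S\cdot C_S=K_S^2\,\mu+2\lambda,\qquad P=K_Y+C_Y .$$
From $C_S^2=\mu L+2\mu\lambda$ and adjunction we get
$$\sum m_i(m_i-1)=(\mu-1)L+2\mu\lambda-2g+2,\tag{2}$$
$$P^2=\sum(m_i-1)-L+2g-2+K_S^2.\tag{3}$$
For $M\ge1$, let $Y_M$ be the blow-up of $S$ at the points with $m_i>M$.

**Lemma 1.4.** *The divisor $P$ is nef and is positive on every curve of $Y$ that meets $C_Y$. Moreover $P^2\ge g-2$. If $A\neq C$ is an irreducible curve on $X$ not contracted by $\psi$, then*
$$P\cdot A\ge\frac\lambda\mu\,F\cdot A,\qquad P\cdot A\ge\Big(\frac\mu M-1\Big)(-K_{Y_M}\cdot A).$$

Here $\lambda F$ is read as $0$ if $S=\mathbb P^2$.

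**Proof.** For such a curve $A$ we have $e_i\cdot A\ge0$ and $C_Y\cdot A\ge0$. Both inequalities follow from
$$\mu P\equiv\lambda F+\sum(\mu-m_i)e_i+(\mu-1)C_Y,$$
$$MP+(\mu-M)K_{Y_M}\equiv\lambda F+\sum_{m_i>M}(\mu-m_i)e_i+\sum_{m_i\le M}(M-m_i)e_i+(M-1)C_Y .$$
The first identity also gives $P\cdot A>0$ when $C_Y\cdot A>0$. An exceptional curve $A$ of $Y\to S$ either has $K_Y\cdot A\ge0$ or is a $(-1)$-curve with $C_Y\cdot A\ge2$. Since $P\cdot C_Y=2g-2$, the first assertion follows.

The system $|P|$ cuts out the complete canonical series on $C$. As $Y$ is rational, its image in $\mathbb P^{g-1}$ cannot be the canonical curve. So the image is a non-degenerate surface, and $P^2\ge g-2$. ∎

**1.5.** We use the logarithmic Bogomolov–Miyaoka–Yau inequality in the following form ([KNS], [La, Theorem 0.1]). Let $(\bar X,\bar D)$ be a projective log canonical surface pair with $\bar D$ reduced, $\bar X\setminus\bar D$ smooth and $K_{\bar X}+\bar D$ effective. Then
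$$(K_{\bar X}+\bar D)^2\le3\chi_{\rm top}(\bar X\setminus\bar D).$$
This is a standard tool for cuspidal curves (cf. [To]). We write $x_+=\max(x,0)$.

**Proposition 1.6.** *We have $P\cdot E_p\ge1$ for every singular point $p$, and*
$$P^2+\sum_{A\subset E}(P\cdot A-1)_+\;\le\;P^2+P\cdot E-s\;\le\;2b+6g+3,$$
*where $A$ runs through the components of $E$.*

**Proof.** If $E_p$ were contracted in $Y$, the map $\mathbb P^2\dashrightarrow Y$ would be regular at $p$ and would invert $f$ near $p$. This is impossible, since $p$ is singular. So the image of $E_p$ is a curve meeting $C_Y$, and $P\cdot E_p\ge1$. This gives the first inequality.

Factor $X\to Y$ into blow-ups, with total transforms $e'_i$, and put $k_i=(K_X+D)\cdot e_i'$. Let $a_i$ be the multiplicity of the image of $D$ at the $i$-th centre. If the $i$-th exceptional curve is not in $D$, then $k_i=a_i-1$. If it is in $D$, then $k_i=a_i-2$, and $a_i\ge1$ because $D$ is connected. So $k_i\ge-1$ in all cases. Let $N$ be the number of indices with $k_i=-1$.

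The class $K_X+C$ is the sum of $P$ and of those $e_i'$ whose centre is off $C$. Hence
$$(K_X+D)^2=(K_X+D)(K_X+C)+b-s\;\ge\; P^2+P\cdot E-N+b-s .$$
The divisor $Z=K_X+D-\sum_{k_i=-1}e_i'$ satisfies $Z^2=(K_X+D)^2+N$ and $Z\cdot P>0$. By Riemann–Roch,
$$\operatorname{vol}(K_X+D)\ge\operatorname{vol}(Z)\ge Z^2\ge P^2+P\cdot E+b-s .$$

Now run the minimal model program for $K_X+D$. It contracts only smooth rational curves, so $C$ survives. Contracting a component of the connected boundary does not change the complement. Any other contracted curve meets the boundary, because $\mathbb P^2\setminus\Gamma$ contains no complete curve. It does so in exactly one point, by the connectedness theorem [KM, Theorem 5.48]. Its contraction therefore removes an affine line from the complement and lowers the Euler characteristic.

Applying 1.5 to the minimal model gives $\operatorname{vol}(K_X+D)\le3(2g+b+1)$. This proves the second inequality. ∎

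## 2. Equisingular families with general moduli

**2.1.** In §§2 and 3 we assume $g\ge10$ and take $C$ *very general*, that is, outside countably many proper subvarieties of $M_g$. We use three properties.

(a) The gonality of $C$ is at least $g/2+1$, there is no $g^2_d$ with $d<d_0$, and $C$ is not a non-trivial cover of a curve of positive genus (cf. [ACGH]). In particular every $g^2_{d_0}$ is base point free. It is also birational, because $d_0<g+2$. In Lemma 1.2 we have $\mu\ge2g/9+2/3$, and $\mu>g/4$ if $S$ is ruled.

(b) A non-constant rational function on $C$ has at least $g$ distinct zeros and poles. Indeed, a function with $t$ distinct zeros and poles has at most $2g-2+t$ branch points other than $0$ and $\infty$. So the curves carrying one depend on at most $2g-3+t$ moduli.

(c) Let $S$ be $\mathbb P^2$ or $\mathbb F_a$. In each linear system on $S$, divide the integral curves of geometric genus $g$ into finitely many smooth irreducible strata along which they are equisingular. Thus they have, locally on the stratum, a simultaneous good resolution by blowing up sections. For $\mathbb F_a$ we also require the distribution of the singular points among the fibres to be constant. For $\mathbb P^2$ we take the strata to be $\mathrm{PGL}_3$-invariant.

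There are countably many strata in all. Hence every model $C_S\subset S$ of $C$ lies in a stratum $U$ that dominates $M_g$. We have $\dim U\ge3g-3$, and $\dim U\ge3g+5$ if $S=\mathbb P^2$.

**2.2.** Consider the points $q$ blown up in the minimal good resolution of $C_S$. Let $m(q)$ be the multiplicity of the strict transform at $q$. Put $w(q)=2$, $1$ or $0$ according as $q$ is *proper*, *free* or *satellite*, that is, lies on zero, one or two exceptional curves.

A *cluster* $I$ is a set of such points that contains the predecessors of each of its members. Put $w(I)=\sum_{q\in I}w(q)$, and let $S_I$ be the blow-up of $I$. Let $\mathcal N_I$ be the normal sheaf of $C\to S_I$ modulo torsion. If $\tau_I$ is the degree of the ramification divisor of this map, then
$$\deg\mathcal N_I=L-\sum_{q\in I}m(q)+2g-2-\tau_I .\tag{4}$$

The following lemma applies to a part of the resolution the method of bounding families by $H^1$-vanishing on the curve (cf. [AC] for equigeneric families, and [GrK], [GrL] for equianalytic and equisingular ones).

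**Lemma 2.3.** *Let $W$ be the space of tangent vectors to $U$ at $C_S$ along which the points of $I$ do not move.*

*(i) $W$ embeds in $H^0(C,\mathcal N_I)$ and has codimension at most $w(I)$ in the tangent space of $U$. If $S$ is ruled and $I$ lies over $t$ fibres, this codimension is at most $\#I+t$.*

*(ii) If $\dim U-w(I)>g$, then $H^1(C,\mathcal N_I)=0$ and*
$$\sum_{q\in I}\big(m(q)-w(q)\big)\le L+g-1-\dim U .$$

**Proof.** Suppose the predecessors of $q$ are fixed to first order. Then $q$ moves on a fixed surface and stays on the exceptional curves through it. So fixing $q$ imposes at most $w(q)$ linear conditions. In the ruled case, fix the $t$ fibres first; then each point imposes at most one condition.

A vector $v\in W$ defines a first order deformation of the map $C\to S_I$ with fixed target, hence a section of $\mathcal N_I$. On the smooth part of $C_S$ this is the section of $\mathcal O_{C_S}(C_S)$ defined by $v$, which is non-zero if $v\ne0$. This proves (i).

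A line bundle with more than $g$ independent sections is non-special. So (ii) follows from (4) and Riemann–Roch. ∎

**Corollary 2.4.** *Let $\Gamma$ be a plane model of $C$ of degree $d$, and suppose that $\rho_d:=3d-2g-6\le g/3-1$. Then*
$$b(\Gamma)\ge\binom{d-1}2-g-\binom{\rho_d+1}2 .$$
*The sum of the $\delta$-invariants of the singular points other than nodes is bounded in terms of $\rho_d$ alone.*

**Proof.** Put $c(q)=m(q)-w(q)\ge0$. This number vanishes only at proper double points and at free simple points. Once a simple point has been blown up, only satellite points are blown up above it. So every point has at most two predecessors with $c=0$.

We claim that $\sum c(q)\le\rho_d$. Otherwise take a minimal cluster $I$ with $\sum_Ic(q)>\rho_d$. It has at most $\rho_d+1$ points with $c>0$, hence at most $3(\rho_d+1)$ points in all. Then $w(I)\le2g$, and Lemma 2.3 (ii) gives a contradiction.

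The reduced exceptional divisor over a singular point $p$ is $\sum(w(q)-1)e_q$, where $q$ runs through the points over $p$. Therefore $r_p=\sum(w(q)-1)m(q)$. Together with $\delta_p=\sum\binom{m(q)}2$ this gives
$$\delta_p-r_p+1=\sum_{q\text{ over }p}\binom{c(q)+1}2.\tag{5}$$
Summing over $p$ proves the inequality.

If $p$ is not a node, then (5) is positive, so there are at most $\rho_d$ such points. Over each of them $\sum(m(q)-1)\le\rho_d+1$, which bounds $\delta_p$. ∎

We return to the notation of 1.3. In sums over $i\le G$, and in the symbol $m_G$, we put $m_i=2$ for $i>n$.

**Proposition 2.5.** *(i) If $\sum_{i\le G}m_i\le L+\Delta$ with $\Delta\ge0$, and $m=m_G$, then*
$$P^2\ge(\mu-1)(G-9)+2\lambda\Big(\frac\mu m-1\Big)-\frac{\mu\Delta}m .$$

*(ii) We have $\sum_{i\le g-2}m_i\le L$ and $P^2\ge(\mu-1)(g-11)$.*

**Proof.** (i) Since $m_i\le\mu$, we have
$$m_i(m_i-1)\le m(m_i-1)+(\mu-1)(m_i-m)_+ .$$
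By assumption $\sum(m_i-m)_+\le L+\Delta-Gm$. So (2) gives
$$m\sum_{i\le n}(m_i-1)\ge2\mu\lambda-(2g-2)+(\mu-1)(Gm-\Delta).$$
Insert this in (3), and use $L=K_S^2\mu+2\lambda$ and $K_S^2\le9$.

(ii) Lemma 2.3 (ii), applied to the first $\min(n,g-2)$ points, gives $\sum_{i\le g-2}(m_i-2)\le L-2g+2$. Now apply (i) with $G=g-2$ and $\Delta=0$. ∎

## 3. Plane models with few self-intersections

**Theorem 3.1.** *There is an integer $g_0\ge14$ with the following property. Let $C$ be a very general curve of genus $g\ge g_0$, and let $\Gamma$ be a plane model of $C$ with $b(\Gamma)\le\delta_0$. Then $\Gamma$ has degree $d_0$ and $b(\Gamma)\ge b_0(g)$.*

**Remark 3.2.** Propositions 1.6 and 2.5 already give an explicit bound. For $g\ge12$, every plane model of a very general curve satisfies
$$b(\Gamma)\ge\frac{(2g-3)(g-11)}{18}-3g-\frac32 .$$

**3.3. Proof of Theorem 3.1.** The proof occupies the rest of this section. We keep the notation of §1 and take $g$ large. All constants implied by $O(\,\cdot\,)$ are absolute.

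Since $b\le\delta_0=\frac29g^2+O(g)$, Proposition 1.6 gives
$$P^2+\sum_{A\subset E}(P\cdot A-1)_+\le\frac49g^2+O(g).\tag{6}$$
By Proposition 2.5 (ii), $\mu=O(g)$.

**3.4.** *We have $\lambda=O(g)$, and hence $L=O(g)$.*

We may assume that $S$ is ruled. Put $k=2\mu>g/2$. Let $G\le n$ be maximal with $G+t\le3g-4$, where $t$ is the number of fibres over which the first $G$ points lie. By Lemma 2.3 (i) the corresponding sheaf $\mathcal N_I$ has a non-zero section. So (4) gives
$$\sum_{i\le G}m_i\le L+2g .$$
If $G=n$, then (3) gives $P^2=O(g)$, contradicting Proposition 2.5 (ii). Hence $G<n$. By maximality $G+t\ge3g-5$, and so $G\ge\frac32g-3$.

Put $m=m_G$. If $m=O(1)$, then Proposition 2.5 (i) with $\Delta=2g$, together with (6), gives $\lambda=O(g)$. It remains to exclude a sequence of examples in which $g\to\infty$ and $m\to\infty$.

Along such a sequence $Gm\le2\lambda+O(g)$, and Proposition 2.5 (i) gives
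$$P^2\ge G(k-m)-o(g^2).$$
By (6), $k-m\le(\frac8{27}+o(1))g$. Since $k>g/2$, this implies
$$m\ge\Big(\frac{11}{54}-o(1)\Big)g,\qquad\frac mk\ge\frac{11}{27}-o(1).$$

Let $h$ be the number of components of $E$ that are horizontal for the ruling. By Lemma 1.4, each of them has $P$-degree at least
$$\frac{2\lambda}k\ge\frac{Gm}k-O(1)\ge\Big(\frac{11}{18}-o(1)\Big)g>k-m+1 .$$
So (6) improves to $(G+h)(k-m)\le(\frac49+o(1))g^2$. As $k-m\ge\mu>g/4$, we get $G+h\le(\frac{16}9+o(1))g$. Therefore
$$t-h\ge\Big(\frac{11}9-o(1)\Big)g .$$

Every fibre $\Phi$ of $X\to\mathbb P^1$ has some number $u_\Phi\ge1$ of components outside $E$, because $E$ is negative definite. Computing the Picard number of $X$ from $\sigma$ and from the ruling gives $\sum(u_\Phi-1)=h-1$. So at least $t-h$ of our $t$ fibres have $u_\Phi=1$.

Let $\Phi$ be one of these, and let $\varepsilon_\Phi$ be the total ramification of $C\to\mathbb P^1$ on it. The image of $\Phi$ in $S$ contains a point $q$ of multiplicity between $m$ and $k/2$. The set $C\cap\Phi$ has $k-\varepsilon_\Phi$ points. At least $m-\varepsilon_\Phi$ and at most $k/2$ of them lie over $q$, so at least $m-\varepsilon_\Phi$ do not.

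Both $\psi^{-1}(q)$ and the closure of its complement in $\Phi$ are connected, and one of the two is contained in $E$. Hence $f$ identifies at least $m-\varepsilon_\Phi$ points of $C\cap\Phi$. Since $\sum\varepsilon_\Phi\le2g-2+2k=O(g)$, we obtain
$$b\ge(t-h)(m-1)-O(g)\ge\Big(\frac{121}{486}-o(1)\Big)g^2 .$$
This is a contradiction, because $\frac{121}{486}>\frac29$.

**3.5.** By 3.4 and Proposition 2.5 (ii), there is a constant $M$ such that the cluster $I$ of points with $m_i>M$ has fewer than $g/2$ elements. The sum of their multiplicities is $O(g)$. Put $Y'=Y_M$. Call a singular point *ordinary* if its branches are smooth with distinct tangents.

*The $\delta$-invariants of the non-ordinary singular points of $C_{Y'}$ have sum $O(g)$.*

The space $W\subset H^0(\mathcal N_I)$ of Lemma 2.3 has dimension at least $2g-3$. By (4), both $\deg\mathcal N_I$ and $\tau_I$ are $O(g)$. So $W$ maps $C$ with degree $O(1)$ onto a curve $C'$, and by 2.1 (a) this map is birational.

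By Castelnuovo's bound, an integral non-degenerate curve of degree $e$ in $\mathbb P^r$ has arithmetic genus at most $e^2/(2r-2)$ (cf. [Ha]). Hence $p_a(C')=O(g)$. We show that the non-ordinary points produce singularities of $C'$.

Let $q$ be a non-ordinary singular point of $C_{Y'}$. Choose coordinates $x,y$ at $q$ such that $x=0$ is not tangent to any branch. Then $\partial/\partial y$ generates $\mathcal N_I$ over $q$. Let $y_\alpha(x)$ be the Puiseux roots; there are at most $M$ of them. Choose $\alpha\ne\alpha'$ such that $\kappa_q=\operatorname{ord}_x(y_\alpha-y_{\alpha'})$ is maximal. Then $\delta_q\le\binom M2\kappa_q$.

Let $v\in W$, and take an arc in $U$ with parameter $u$ and tangent vector $v$. Extend the coordinates to the family of blown-up surfaces, compatibly with its first order trivialisation. By equisingularity (cf. [Za]), the roots are fractional power series in $x-x_0(u)$ depending holomorphically on $u$, and
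$$y_\alpha-y_{\alpha'}=(x-x_0(u))^{\kappa_q}\cdot\text{unit}.$$
The section $v$ is given on the root $\alpha$ by $v_\alpha=\partial y_\alpha/\partial u|_{u=0}$. Hence
$$\operatorname{ord}_x(v_\alpha-v_{\alpha'})\ge\kappa_q-1 .$$

Fix a general $v'\in W$, and let $\beta_q$ be the degree of the part of the base divisor of $W$ lying over $q$. The function $\varphi=v/v'$ is regular over $q$, and
$$\varphi_\alpha-\varphi_{\alpha'}=\frac{(v_\alpha-v_{\alpha'})-\varphi_{\alpha'}(v'_\alpha-v'_{\alpha'})}{v'_\alpha}.$$
Therefore
$$\operatorname{ord}_x(\varphi_\alpha-\varphi_{\alpha'})\ge\kappa_q-1-\beta_q.\tag{7}$$
Condition (7) is preserved by sums, products and inverses of units. So it holds for all functions on $C'$ that are regular at the images of the points over $q$. If (7) imposes $\gamma_q$ linear conditions on germs of functions on $C$, it follows that $\sum_q\gamma_q\le p_a(C')$.

If $\alpha$ and $\alpha'$ lie on different branches, test (7) on the germs equal to $x^i$ on one branch and to $0$ on the other. This gives $\gamma_q\ge\kappa_q-1-\beta_q$. If they lie on the same branch, with parameter $z$ a root of $x$, the germs $x^iz$ give $\gamma_q\ge\kappa_q-2-\beta_q$.

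If all branches at $q$ are smooth, then $\kappa_q\ge2$. Otherwise the contribution $\tau_q$ of $q$ to $\tau_I$ is positive. In both cases
$$\kappa_q\le2(\gamma_q+\beta_q+\tau_q).$$
Summing over $q$ proves the assertion. With (3) it yields
$$P^2=\sum_{q\in\operatorname{Sing}C_{Y'}\text{ ordinary}}(m(q)-1)+O(g).\tag{8}$$

**3.6.** Let $J$ be the set of components of $E$ not contracted by $\psi$, and put $j=\#J$.

*We have $j=O(g)$, $S=\mathbb P^2$ and $\deg C_S=d_0+O(1)$.*

If $A\in J$ and $K_{Y'}\cdot A<0$, then $P\cdot A\ge\mu/M-1$ by Lemma 1.4. By (6) there are $O(g)$ such curves.

To count the others, let $\Theta$ denote tangent sheaves. The space $H^2(\Theta_X(-\log E))$ is dual to $H^0(\Omega^1_X(\log E)\otimes K_X)$, which embeds in $H^0(\Omega^1_{\mathbb P^2}(-3))=0$. So the first map in
$$H^1(\Theta_X)\longrightarrow\bigoplus_{A\in J}H^1(\mathcal N_{A/X})\longrightarrow\bigoplus_{A\in J}H^1(\mathcal N_{A\to Y'})$$
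is surjective. The second is surjective as well, since the two normal sheaves agree generically on $A$.

The composite factors through the cohomology of the pull-back of $\Theta_{Y'}$, which is $H^1(\Theta_{Y'})$. As $\chi(\mathcal N_{A\to Y'})=-K_{Y'}\cdot A-1$, at most $h^1(\Theta_{Y'})$ curves $A\in J$ have $K_{Y'}\cdot A\ge0$. Finally $h^1(\Theta_{Y'})\le h^1(\Theta_S)+g$, and $h^1(\Theta_{\mathbb F_a})\le a=O(1)$ by (1) and 3.4. Thus $j=O(g)$.

Comparing Picard numbers, $\psi$ contracts no more curves than $\sigma$. Hence
$$\text{at most $j$ curves contracted by $\psi$ lie outside $E$.}\tag{9}$$
So for all but $j$ of the points $q$ in (8), the preimage of $q$ in $X$ lies in $E$, and $f$ identifies the $m(q)$ branches at $q$. Since $m(q)\le M$, we get
$$b\ge P^2-O(g).$$
Proposition 2.5 (ii) now gives $\mu\le\frac29g+O(1)$. By 2.1 (a), $S$ is not ruled, and $d:=\deg C_S$ satisfies $d_0\le d\le d_0+O(1)$.

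**3.7.** *The set $J$ is empty.*

By Corollary 2.4, all multiplicities of $C_S$ are $O(1)$, and its number of nodes is
$$\nu=\binom{d-1}2-g-O(1)\ge\delta_0-O(1).\tag{10}$$
Enlarging $M$, we may assume $Y_M=S$. Then Lemma 1.4 gives $P\cdot A\ge3(\mu/M-1)\deg\psi(A)$ for $A\in J$. By (6),
$$\sum_{A\in J}\deg\psi(A)=O(g).\tag{11}$$

Suppose $j\ge1$. By (9) there is a set $B\subset S$ of at most $j$ points such that $\sigma$ is constant on $\psi^{-1}(q)$ for all $q\notin B$. Let $T\subset C$ be the set of points lying over $\bigcup_{A\in J}\psi(A)\setminus B$. Then $f$ maps $T$ into the set of at most $j$ points $\sigma(A)$.

The map $f$ also identifies the two branches at each node of $C_S$ outside $B$. Each such pair is contained in $T$ or disjoint from it, and at most $\#T/2$ pairs are contained in $T$. Hence
$$b\ge\Big(\nu-j-\frac{\#T}2\Big)+(\#T-j).$$
By (10) and $b\le\delta_0$, we get $\#T=O(j)$. Adding the points over $B$, we see that only $O(j)$ points of $C$ lie over $\bigcup\psi(A)$.

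On the other hand, divide the equation of $\psi(A)$ by a power of a general linear form. This gives a function on $C$ with $d$ distinct poles. By 2.1 (b), at least $g-d\ge g/4$ points of $C$ lie over each curve $\psi(A)$. In particular $g=O(j)$.

By (11), at least half of the curves $\psi(A)$ then have degree $O(1)$. Choose $R=\lfloor\sqrt g\rfloor$ of them. Only $O(1)$ points of $C$ lie over the intersection of any two. So at least $Rg/4-O(R^2)$ points of $C$ lie over their union. For large $g$ this contradicts the bound $O(j)=O(g)$. Thus $J$ is empty.

It follows that $\sigma$ and $\psi$ contract the same curves, so $\Gamma$ is projectively equivalent to $C_S$. From $\nu\le b\le\delta_0$ and (10) we get $d=d_0$. Corollary 2.4 now gives $b\ge b_0(g)$. ∎

## 4. Models of minimal degree with a multiple point

**Proposition 4.1.** *A general curve of genus $g\ge14$ has a plane model of degree $d_0$ with a point of multiplicity at least $\rho+2$. Such a model satisfies $b\le b_0(g)$.*

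The second assertion follows from (5), and the first is clear for $\rho=0$. For $\rho=1,2$ put $e=\rho+2$. By 2.1 (a), it suffices to find a non-degenerate map $f:C\to\mathbb P^2$ of degree $d_0$ and an effective divisor $Z$ of degree $e$ such that $f$ is constant on the scheme $Z$. We start with $g=10$ and $g=14$, and then pass from $g$ to $g+3$.

**4.2. The initial cases.** Let $(g,e)=(10,3)$ or $(14,4)$. Let $|A|$ be a complete pencil of degree $g/2+1$, and put $B=K_C-A$. Then $h^0(B)=2e-1$ and $\deg B=g+2e-4$.

Consider the evaluation map $H^0(B)\otimes\mathcal O\to B^{[e]}$ to the tautological bundle of rank $e$ on the symmetric product $C^{(e)}$. By the secant plane formula [ACGH, Chapter VIII, §4], the Porteous class of the locus where it is not surjective has degree
$$\sum_i(-1)^i\binom{g+2e-2-\deg B}i\binom g{e-i}=\binom ge-2\binom g{e-1}+\binom g{e-2}.$$
This equals $40$, respectively $364$. So the locus is non-empty, and there is a divisor $Z$ with $h^0(B-Z)\ge e$. By Riemann–Roch, $h^0(A+Z)\ge3$.

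The degree of $A+Z$ is $d_0$. A net containing the pencil $|A|+Z$ is therefore base point free, and it defines the required map.

**4.3. The inductive step.** We attach a conic at four points, as in [Se]. Let $(f,Z)$ be a pair as above on a very general curve $C$ of genus $g$.

There are only finitely many such pairs up to $\mathrm{PGL}_3$. Indeed, apply Lemma 2.3 (ii) to the cluster consisting of the multiple point. It shows that the stratum $U$ containing $f(C)$ has dimension at most $3g+5$. So the general fibre of $U\to M_g$ is a finite union of orbits. For given $f$ there are finitely many $Z$.

Glue $\mathbb P^1$ to $C$ by identifying four distinct points $t_i$ with four general points $p_i$. The result is a stable curve $C^+$ of genus $g+3$.

There is a unique map $\mathbb P^1\to\mathbb P^2$ of degree 2 sending $t_i$ to $f(p_i)$. To see this, note that the values of a binary quadratic form at the $t_i$ satisfy a single linear relation, with all coefficients non-zero. The same holds for vectors representing the $f(p_i)$. Up to a common factor, there is a unique rescaling of these vectors that makes the two relations agree.

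We obtain a map $f^+:C^+\to\mathbb P^2$ of degree $d_0+2$. Near $(f^+,Z)$, the space of such pairs on the fixed curve $C^+$ has dimension 8.

Let $V$ be the base of the versal deformation of $C^+$. At $f^+$, the relative space of maps to $\mathbb P^2$ has dimension at least $\dim V+3(d_0+2)-2(g+2)$. The divisor $Z$, which lies in the smooth locus, adds $e$ parameters. Constancy on $Z$ is given by $2(e-1)$ equations. So the relative space of pairs has dimension at least
$$\dim V+3d_0-2g+4-e=\dim V+8 .$$
Hence it dominates $V$. Since $d_0+2$ is the minimal degree in genus $g+3$ and $\rho$ is unchanged, this proves Proposition 4.1. ∎

## 5. Applications and examples

Proposition 1.6 holds for special curves too. This allows us to replace "very general" by "general", although the degrees of plane models are unbounded.

**Theorem 5.1.** *For $g\ge g_0$ there is a dense Zariski-open subset of $M_g$ whose curves $C$ have the following properties.*

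*(i) The least number of self-intersections of a plane model of $C$ is $b_0(g)$.*

*(ii) Every plane model of $C$ with at most $\delta_0$ self-intersections has degree $d_0$.*

**Proof.** Fix $g$. Let $\Sigma\subset M_g$ be the set of curves of gonality at least 5 having a plane model with $b\le\delta_0$ that violates the conclusion of Theorem 3.1. By Proposition 4.1, it suffices to show that $\Sigma$ is not Zariski dense. For each such model form $Y$ and $P$ as in §1, and let $D_Y$ be the image of $D$.

We first show that the pairs $(Y,D_Y)$ form a bounded family. By Proposition 1.6, the numbers $P^2$, $K_Y\cdot P=P^2-2g+2$ and $P\cdot E-s$ are bounded. By Lemma 1.4 and the Hodge index theorem, the curves of $P$-degree zero on $Y$ are $(-2)$-curves. After contracting them, $P$ becomes an ample Cartier divisor on a normal surface. Polarized normal surfaces with a fixed Hilbert polynomial are bounded [Ko], so the pairs $(Y,P)$ are bounded.

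All but boundedly many of the trees $E_p$ have $P\cdot E_p=1$, and each of these gives a different curve $A\subset Y$ with $P\cdot A=1$. Such a curve does not move. Otherwise the Hodge index theorem would give $A^2=0$, and then $C_Y\cdot A=1-K_Y\cdot A\le3$, contrary to the assumption on the gonality. In a bounded family, the number of rigid curves of bounded degree is bounded. Hence $s$ and $P\cdot E$ are bounded, and so are the pairs $(Y,D_Y)$.

Divide these pairs, with the component $C_Y$ marked, into finitely many families over smooth irreducible bases, each admitting a simultaneous log resolution. Suppose $\Sigma$ is dense. Then one of these families dominates $M_g$ and contains a pair coming from a model $\Gamma$ as above.

Choose a log resolution of this pair that dominates both $X$ and the given resolution. The additional blow-ups extend over an analytic neighbourhood in the base, with the same incidences with the normal crossing divisor. The morphism to $\mathbb P^2$ is a sequence of contractions of $(-1)$-curves, so it extends as well, and $\mathbb P^2$ is rigid.

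Thus all nearby curves of the family have plane models with the same degree and the same $b$ as $\Gamma$. Some of these curves are very general, which contradicts Theorem 3.1. ∎

**Corollary 5.2.** *Let $C$ be as in Theorem 5.1; such curves exist over $\overline{\mathbb Q}$. Then every smooth curve in $\mathbb A^2$ birational to $C$ has at least $b_0(g)+1=\frac29g^2-O(g)$ places at infinity.*

**Proof.** The $\overline{\mathbb Q}$-points are Zariski dense in $M_g$. All singular points of the projective closure lie at infinity, so $b$ is smaller than the number of places there. ∎

**5.3. Examples.** For a very general curve of genus $g\ge g_0$, formula (5) and the bound $\sum c(q)\le\rho$ describe the models with $b=b_0(g)$.

(a) If $g=3\ell$, they are nodal curves of degree $2\ell+2$.

(b) If $g=3\ell+1$, they have degree $2\ell+3$ and, besides nodes, exactly one ordinary cusp, tacnode or ordinary triple point. The last case occurs by Proposition 4.1.

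(c) If $g=3\ell+2$, they have degree $2\ell+4$ and, besides nodes, exactly one ordinary quadruple point. A model of this degree with nodes and two cusps has one self-intersection more.

**5.4. Problem.** Find the least admissible $g_0$, and the minimum of $b$ in the remaining genera. For $g=11$ no model of degree $d_0=10$ of a very general curve attains $b_0(g)$, since projection from a quadruple point would give a pencil of degree 6.
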